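\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title[Spectral minimal partitions of balls]{Conical structure of spectral minimal partitions\\ of balls in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

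\begin{abstract}
Divide an $n$-dimensional ball into $k$ cells so that the largest of their first Dirichlet eigenvalues is as small as possible. We prove that, for every $k\le n+1$, the minimizers are exactly the cones over the minimizers of the same problem on the boundary sphere, and that these cones depend on at most $k-1$ variables. The ball may be Euclidean, spherical or hyperbolic. In particular, the Mercedes star conjecture holds in every dimension: the only minimal $3$-partition of a Euclidean ball consists of three wedges of angle $2\pi/3$. The proof has two steps. First, we glue the eigenfunctions of a minimal partition of a sphere with alternating signs, as De Lellis, Hirsch, Marchese, Spolaor and Stuvard do in their work on minimal hypersurfaces modulo $p$, and we use the derivatives of the resulting harmonic function as unstable directions. Second, we transplant partitions radially from the ball to the $n$-sphere.
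\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the radial structure of the spectral minimal $k$-partitions of a ball of dimension $n\ge k-1$. The general theory of such partitions is due to Conti, Terracini and Verzini \cite{CTV2} and to Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT1}; see \cite{BH} for a survey. We use the formulation of \cite{HHT1}.

\begin{definition}\label{d:partition}
Let $\Omega$ be a geodesic ball or a sphere, and let $k\ge2$. For a measurable set $\omega\subset\Omega$ put
\[
\lambda(\omega):=\inf\big\{\cR(u)\,:\,u\in H^1_0(\Omega)\setminus\{0\},\ u=0\text{ a.e. outside }\omega\big\},
\qquad \cR(u):=\frac{\int|\nabla u|^2}{\int u^2}\,.
\]
If $\lambda(\omega)<\infty$ the infimum is attained, and a nonnegative minimizer is called a \emph{ground state} of $\omega$. A \emph{$k$-partition} is a $k$-tuple $(\omega_1,\dots,\omega_k)$ of pairwise disjoint measurable subsets of $\Omega$, considered up to null sets. Its \emph{energy} is $\max_i\lambda(\omega_i)$. The least energy is denoted by $\fL_k(\Omega)$, and the partitions attaining it are called \emph{minimal}.
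\end{definition}

Minimal partitions exist by Rellich's theorem. Those found below have open cells and continuous ground states. Our results therefore also hold, up to null sets, for partitions into open sets with the usual Dirichlet eigenvalue.

The \emph{$Y$-partition} of $\R^n$, $n\ge2$, is the product of $\R^{n-2}$ with three planar sectors of angle $2\pi/3$. We give the same name to its traces on balls and spheres centered at the origin. To our knowledge, the following is what was known for balls and spheres.
\begin{itemize}
\item[(a)] When $k=2$, the minimal partitions are the nodal partitions of second eigenfunctions, see \cite{HHT1}.
\item[(b)] When $k=3$, the $Y$-partition is minimal on $\Sph^2$ by \cite{HHT2}. Ognibene and Velichkov \cite{OV} proved the same on all spheres; a key ingredient is the frequency gap of Soave and Terracini \cite{ST}. For $k=4$ the tetrahedral partition of $\Sph^2$ is conjectured in \cite{HHT2} to be minimal. The local structure of tetrahedral junctions is studied in \cite{DS}.
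\item[(c)] In the disc, four equal sectors are minimal \cite{HHT1}. The same statement for three sectors is the \emph{Mercedes star conjecture}. Helffer and Hoffmann-Ostenhof \cite{HH1} proved it assuming that the center lies on an interface. We also recall, without having been able to check the reference, a 2026 preprint of M.~Sundqvist which settles $k=3$ for the disc and for the planar harmonic oscillator by a radial transplantation to $\Sph^2$. We therefore claim no novelty for these two planar cases, nor for the idea of transplanting radially.
\item[(d)] In balls of dimension $n\ge3$, existence and regularity are known \cite{HHT3,TT}, but no minimal partition with $k\ge3$ had been identified.
\end{itemize}

Our first result settles the case of three cells in every dimension. We write $j_\nu$ for the first positive zero of the Bessel function $J_\nu$.

\begin{theorem}\label{t:Y}
Let $B_1$ be the unit ball of $\R^n$, $n\ge2$. Then $\fL_3(B_1)=j_{(n+1)/2}^2$. Up to rotations and relabeling, the $Y$-partition is the only minimal $3$-partition of $B_1$.
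\end{theorem}

It is a consequence of a structure theorem which allows any number of cells up to $n+1$. Given a partition $(\sigma_i)$ of $\Sph^{n-1}$, the \emph{cone} over it in a geodesic ball is the partition with cells $\{(r,\theta):\theta\in\sigma_i\}$, in polar coordinates about the center.

\begin{theorem}\label{t:main}
Let $n\ge2$ and $2\le k\le n+1$. Let $B$ be a geodesic ball in $\R^n$, $\Hyp^n$ or $\Sph^n$, of radius less than $\pi$ in the last case.
\begin{itemize}
\item[(i)] A $k$-partition of $B$ is minimal if and only if it is the cone over a minimal $k$-partition of $\Sph^{n-1}$.
\item[(ii)] The corresponding cones in $\R^n$ are invariant under translations along a common subspace of dimension $n-k+1$.
\item[(iii)] There is a number $\alpha_k$, depending only on $k$, such that the Euclidean unit ball satisfies $\fL_k(B_1)=j^2_{\alpha_k+n/2-1}$.
\end{itemize}
\end{theorem}

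Thus, for fixed $k\ge3$, the problems in all balls of dimension at least $k-1$ are equivalent to a single problem on $\Sph^{k-2}$. We do not solve that problem for $k\ge4$, and we do not treat the sum of the eigenvalues. The bound $k\le n+1$ cannot be raised in general, see Remark \ref{r:sharp}.

Our starting point comes from a different subject. De Lellis, Hirsch, Marchese, Spolaor and Stuvard \cite[Section 8]{DHMSS} classify the homogeneous solutions of the linearized Plateau problem modulo $p$. Such a solution cuts the sphere into cells, and on each cell it is described by a first eigenfunction. They attach weights and signs to these eigenfunctions, so that a transmission condition joins them into one harmonic function across the regular interfaces. They then remove the remaining singular set, which has codimension two. For a partition the signs cannot be chosen globally, as the $Y$-partition shows. We keep the harmonic function defined up to sign, and we remove the singular set for its \emph{derivatives}. These have lower degree, hence lower eigenvalue, and minimality leaves room for only $k-1$ of them.

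Several ingredients have other precedents. In dimension two, double coverings and Aharonov--Bohm operators play the role of our signs \cite{HHT2,HH2}, and Proposition \ref{p:index} corresponds to the magnetic characterization of \cite{HH2}. Gluing with signs is also used in \cite{ST}. Reducing the dimension by testing stability with translations is familiar from Gaussian isoperimetry, see \cite{MN}. Section \ref{s:synopsis} describes the proof in full.

\section{Synopsis}\label{s:synopsis}

For $N\ge2$ define $\alpha_k(N)>0$ by
\[
\fL_k(\Sph^{N-1})=\alpha_k(N)\big(\alpha_k(N)+N-2\big).
\]
Two ground states of a partition span a two-dimensional space, so the min-max principle gives $\fL_k(\Sph^{N-1})\ge N-1$, that is, $\alpha_k(N)\ge1$. On the circle, a cell with eigenvalue $\lambda$ contains an arc of length $\pi/\sqrt\lambda$. Hence $\alpha_k(2)=k/2$, and the minimal partitions of $\Sph^1$ consist of $k$ equal arcs. The first step concerns higher dimensional spheres.

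\begin{theorem}[Dimension reduction]\label{t:sphere}
Let $N\ge3$, let $(\omega_i)$ be a minimal $k$-partition of $\Sph^{N-1}$, and let $\varphi_i$ be a ground state of $\omega_i$.
\begin{itemize}
\item[(i)] $\lambda(\omega_i)=\fL_k(\Sph^{N-1})$ for every $i$. Up to null sets, $\omega_i=\{\varphi_i>0\}$ and the cells cover the sphere.
\item[(ii)] The $\alpha_k(N)$-homogeneous extensions of the $\varphi_i$ to $\R^N$ are continuous, and harmonic where positive. They are invariant under translations along a common subspace of codimension at most $k-1$.
\item[(iii)] If $N\ge k$, then $\alpha_k(N)=\alpha_k(N-1)$.
\end{itemize}
\end{theorem}

By (iii), $\alpha_k(N)$ has the same value for all $N\ge\max\{k-1,2\}$. This value is the number $\alpha_k$ of Theorem \ref{t:main}. In particular $\alpha_3=3/2$.

For the second step let $n$, $k$ and $B$ be as in Theorem \ref{t:main}, and set
\begin{equation}\label{e:constants}
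\alpha:=\alpha_k,\qquad \mu:=\alpha(\alpha+n-2)=\fL_k(\Sph^{n-1}),\qquad \Lambda_0:=\alpha(\alpha+n-1)=\fL_k(\Sph^n).
\end{equation}
The hypothesis $k\le n+1$ is what makes the same $\alpha$ appear in both formulas. Write the metric of $B$ as $dr^2+a(r)^2d\theta^2$, $0<r<\rho$, where $a=r$, $\sinh r$ or $\sin r$ according to the curvature $\kappa=0$, $-1$ or $1$. Let $\Lambda$ be the first eigenvalue, and $F>0$ the first eigenfunction, of
\begin{equation}\label{e:radial}
-a^{1-n}(a^{n-1}F')'+\mu a^{-2}F=\Lambda F,\qquad F(\rho)=0.
\end{equation}
Near $r=0$, the function $F$ is $r^\alpha$ times a smooth positive function. For the Euclidean unit ball, $F$ is a multiple of $r^{1-n/2}J_\nu(j_\nu r)$ and $\Lambda=j_\nu^2$, with $\nu=\alpha+n/2-1$.

Normalize $F$ by $\int_0^\rho F^2a^{n-3}\,dr=1$. We introduce a new radial coordinate $s\in(0,1)$ and the \emph{profile} $I$ by
\[
s:=\int_0^rF^2a^{n-3},\qquad I(s):=F^2a^{n-2}.
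\]
If $u=Fv$, then $|\nabla u|^2=F^2|\nabla v|^2+\nabla F\cdot\nabla(Fv^2)$. Integrating by parts and using \eqref{e:radial}, we get
\begin{equation}\label{e:normal}
q(u):=\int_B\big(|\nabla u|^2-\Lambda u^2\big)=\int_0^1\!\!\int_{\Sph^{n-1}}\big(I^2(\partial_sv)^2+|\nabla_\theta v|^2-\mu v^2\big)\,d\theta\,ds .
\end{equation}
This holds when $u$ is smooth and compactly supported in the punctured ball. It also holds when $v=f(\theta)$ with $f\in H^1(\Sph^{n-1})$, because $FF'a^{n-1}$ vanishes at $r=0$ and at $r=\rho$.

The same construction applies to the whole sphere $\Sph^n$, with $a=\sin r$ and $\rho=\pi$. There \eqref{e:radial} is solved by a multiple $F_0$ of $\sin^\alpha r$, with eigenvalue $\Lambda_0$. Denote the corresponding profile by $I_0$ and the corresponding form by $q_0$. In the coordinates $(s,\theta)$, the forms $q$ and $q_0$ differ only through their profiles.

\begin{proposition}[Comparison of profiles]\label{p:profile}
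$I(s)>I_0(s)$ for every $s\in(0,1)$.
\end{proposition}

For a function $u=Fv(s,\theta)$ on $B$, we define a function on $\Sph^n$ by $Tu:=F_0\,v(s,\theta)$. The map $T$ is injective, and it sends functions with disjoint supports to functions with disjoint supports.

\begin{proposition}[Transplantation]\label{p:transplant}
If $u=Fv\in H^1_0(B)$, then $Tu\in H^1(\Sph^n)$ and
\[
q_0(Tu)+\cD(u)\le q(u),\qquad\text{where}\quad \cD(u):=\int_0^1\!\!\int_{\Sph^{n-1}}(I^2-I_0^2)(\partial_sv)^2\,d\theta\,ds .
\]
\end{proposition}

A partition of $B$ with energy at most $\Lambda$ is therefore carried to a minimal partition of $\Sph^n$. Theorem \ref{t:sphere}(i) then forces $\cD$ to vanish on all its ground states, and so the partition is a cone.

Theorem \ref{t:sphere} is proved in Part 1, that is, in Sections \ref{s:overview}--\ref{s:proof-sphere}. In Part 2, Section \ref{s:profile} proves Proposition \ref{p:profile}, and Section \ref{s:conclusion} proves Proposition \ref{p:transplant} and the two main theorems.

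\part{Spherical theory}

\section{Overview}\label{s:overview}

Throughout this part we make the following assumption.

\begin{assumption}\label{a:main}
$N\ge3$, $S:=\Sph^{N-1}$, $\fL:=\fL_k(S)$ and $\alpha:=\alpha_k(N)$. The partition $(\omega_i)$ of $S$ is minimal, and $\varphi_i$ is a ground state of $\omega_i$ with $\|\varphi_i\|=1$. Here $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(S)$.
\end{assumption}

For a $k$-tuple $(u_i)$ we write $\hat u_i:=u_i-\sum_{j\ne i}u_j$. The only substantial result which we quote is the regularity theorem for segregated harmonic functions.

\begin{theorem}[\cite{CTV1,CL,TT}]\label{t:regularity}
Let $A\subset\R^N$ be open and connected. Let $U_1,\dots,U_k\in H^1_{\rm loc}(A)$ be nonnegative and not all zero, with $U_iU_j=0$ for $i\neq j$. Assume that $\Delta U_i\ge0$ and $\Delta\hat U_i\le0$ in the sense of distributions, for every $i$. Then the $U_i$ are locally Lipschitz, and the zero set of $U:=\sum_iU_i$ is a disjoint union $\Sigma\cup Z$ with the following properties.
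\begin{itemize}
\item[(a)] $Z$ is closed in $A$ and has Hausdorff dimension at most $N-2$.
\item[(b)] $\Sigma$ is a $C^1$ hypersurface. At each of its points, $|\nabla U|$ has the same nonzero limit from both sides.
\item[(c)] $|\nabla U(y)|\to0$ as $y$ tends to any point of $Z$.
\end{itemize}
\end{theorem}

Lipschitz continuity is proved in \cite{CTV1}. For (a) and (b) see \cite[Theorem 1.1 and Section 8]{TT}. There $Z$ is the set of zeros at which Almgren's frequency exceeds $1$, so that $\sup_{B_r(x)}U=o(r)$ for $x\in Z$. Property (c) then follows from the estimate $\sup_{B_{r/2}(x)}|\nabla U|\le Cr^{-1}\sup_{B_r(x)}U$ of \cite{GS}, which applies because $(U_i)$ is an energy minimizing map into a tree \cite{WZ}.

\subsection{Strategy of the proof}
In Section \ref{s:weights} we find weights for which the homogeneous extensions of the $\varphi_i$ satisfy the hypotheses of Theorem \ref{t:regularity}. In Section \ref{s:gluing} we glue them with signs and show that the associated quadratic form has index at most $k-1$. In Section \ref{s:proof-sphere} we show that each nonzero directional derivative contributes to this index.

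\section{Choice of the weights}\label{s:weights}

The next lemma is the spherical version of \cite[Theorem 3.4]{HHT1}. Since we need it for every minimal partition and in every dimension, we include a proof. The competitors are those of \cite{CTV2}.

\begin{lemma}\label{l:weights}
There are numbers $\beta_i\ge0$, not all zero, such that the functions $u_i:=\beta_i\varphi_i$ satisfy $-\Delta u_i\le\fL u_i$ and $-\Delta\hat u_i\ge\fL\hat u_i$ on $S$.
\end{lemma}

\begin{proof}
Fix a smooth function $\psi\ge0$ on $S$. Test the Euler--Lagrange equation of $\varphi_i$ with $\psi\min\{\varphi_i/\tau,1\}$ and let $\tau\downarrow0$. This gives $-\Delta\varphi_i\le\lambda(\omega_i)\varphi_i\le\fL\varphi_i$. So the first inequality holds for any weights.

\medskip
\textbf{Step 1: penalization.} For $\eps>0$ let $G(t_1,\dots,t_k):=\eps\log\sum_le^{t_l/\eps}+\eps\sum_lt_l$. Consider the functional
\[
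\mathcal F(w):=G\big(\cR(w_1),\dots,\cR(w_k)\big)+\sqrt\eps\,\sum_l\Big\|\frac{w_l}{\|w_l\|}-\varphi_l\Big\|^2
\]
on $k$-tuples of nonzero, nonnegative $H^1$ functions with $w_iw_j=0$ for $i\ne j$. It is invariant under rescaling of each component. By the direct method it has a minimizer $v$ with $\|v_l\|=1$. We have $\max_l\cR(v_l)\ge\fL$ and $\mathcal F(\varphi)\le\fL+C\eps$. Hence
\begin{equation}\label{e:close}
\cR(v_l)\le\fL+C\eps,\qquad \|v_l-\varphi_l\|^2\le C\sqrt\eps .
\end{equation}
Let $c_l$ be the value of $\partial_lG$ at $(\cR(v_1),\dots,\cR(v_k))$. Then
\begin{equation}\label{e:weights}
\sum_lc_l=1+k\eps,\qquad \eps\le c_l\le\eps+e^{(\cR(v_l)-\fL)/\eps}.
\end{equation}
Set $z_l:=\sqrt{c_l}\,v_l$, so that $z$ also minimizes $\mathcal F$, and set
\[
f_l:=\cR(v_l)z_l+\sqrt{\eps/c_l}\,\big(\varphi_l-\langle\varphi_l,v_l\rangle v_l\big).
\]
By \eqref{e:close} and \eqref{e:weights}, $\|f_l-\fL z_l\|\to0$ as $\eps\to0$.

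\medskip
\textbf{Step 2: variations.} Keep $\eps$ fixed. The functional $\mathcal F$ is a smooth function of the numbers $\|\nabla w_l\|^2$, $\|w_l\|^2$ and $\langle w_l,\varphi_l\rangle$. Suppose that $w=w(t)$ is a family of competitors for which $\|w_l-z_l\|$ and $\|\nabla w_l\|^2-\|\nabla z_l\|^2$ are $O(t)$ for each $l$. Taylor's formula gives
\begin{equation}\label{e:taylor}
0\le\mathcal F(w)-\mathcal F(z)=\sum_l\Big(\|\nabla w_l\|^2-\|\nabla z_l\|^2-2\langle f_l,w_l-z_l\rangle\Big)+O(t^2).
\end{equation}
First replace a single $z_j$ by $z_j\pm t\min\{z_j,\tau\}$, with $\tau>0$ fixed. We obtain
\begin{equation}\label{e:layer}
\int_{\{z_j\le\tau\}}|\nabla z_j|^2=\int f_j\min\{z_j,\tau\}\le C\tau .
\end{equation}
Next fix $i$, and take $w_i:=(\hat z_i+t\psi)^+$ and $w_j:=(z_j-t\psi)^+$ for $j\ne i$. These functions have disjoint supports, and they satisfy $\hat w_i=\hat z_i+t\psi$ and $|w_l-z_l|\le t\psi$. Consequently
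\begin{align*}
\sum_l\big(\|\nabla w_l\|^2-\|\nabla z_l\|^2\big)&=2t\int\nabla\hat z_i\cdot\nabla\psi+O(t^2),\\
\sum_l\langle z_l,w_l-z_l\rangle&=t\int\hat z_i\psi+O(t^2).
\end{align*}
In the first sum, each term with $l\ne i$ is $O(t)$ by \eqref{e:layer}. Hence so is the term with $l=i$, and \eqref{e:taylor} applies. Dividing by $2t$ and letting $t\downarrow0$, we find
\[
\int\nabla\hat z_i\cdot\nabla\psi\ge\fL\int\hat z_i\psi-\sum_l\int|f_l-\fL z_l|\,\psi .
\]

\textbf{Step 3: limit.} Along a sequence $\eps\to0$ we have $\sqrt{c_l}\to\beta_l$, with $\sum_l\beta_l^2=1$. By \eqref{e:close}, $z_l\rightharpoonup\beta_l\varphi_l$ in $H^1(S)$. The last inequality passes to the limit.
\end{proof}

Let $U_i$ be the $\alpha$-homogeneous extension of $u_i$, and put $U:=\sum_iU_i$. Since $\fL=\alpha(\alpha+N-2)$, Theorem \ref{t:regularity} applies in $A=\R^N\setminus\{0\}$. In particular $\{U=0\}$ is a null set. If $\beta_i$ were zero, $U$ would vanish a.e. on the cone over $\omega_i$, which has positive measure. So \emph{all} the weights are positive. It also follows that $\omega_i=\{u_i>0\}$ up to a null set, and from now on $\omega_i$ denotes this open set. On $\omega_i$ we have $\hat u_i=u_i$, so $-\Delta u_i=\fL u_i$ there. Testing with $(u_i-\delta)^+$ and letting $\delta\downarrow0$ gives $\lambda(\omega_i)=\cR(u_i)=\fL$.

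This proves Theorem \ref{t:sphere}(i) and the first sentence of (ii).

\section{Gluing with signs and the index bound}\label{s:gluing}

The sets $\Sigma$ and $Z$ are cones. Thus $Z\cap S$ is a compact set of dimension at most $N-3$, and its complement
\[
M:=S\setminus Z
\]
is open and connected.

Near a point of $\Sigma$, each of the two sides lies in the positivity set of a single function, say $U_i$ and $U_j$. If $i=j$, then $U_i=\hat U_i$ would be harmonic and nonnegative near that point, with an interior zero. This is impossible. So $i\ne j$, and
\begin{equation}\label{e:glue}
U_i-U_j=\hat U_i=-\hat U_j\quad\text{is harmonic near the point, with nonzero gradient.}
\end{equation}
Let $\Sigma_{ij}=\Sigma_{ji}$ be the part of $\Sigma\cap S$ which separates $\omega_i$ from $\omega_j$. These sets are pairwise disjoint smooth hypersurfaces, closed in $M$, and $\omega_i\cup\Sigma_{ij}\cup\omega_j$ is open. Since $M$ is connected, so is the graph on $\{1,\dots,k\}$ whose edges are the pairs with $\Sigma_{ij}\ne\emptyset$.

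\begin{definition}\label{d:signed}
A \emph{signed function} is a smooth function $\phi$ on $\bigcup_i\omega_i$ such that, for all $i\ne j$, the function equal to $\phi$ on $\omega_i$ and to $-\phi$ on $\omega_j$ extends smoothly across $\Sigma_{ij}$. We denote by $\cC$ the space of signed functions which vanish outside a compact subset of $M$.
\end{definition}

The operator $L:=-\Delta-\fL$ maps signed functions to signed functions. If $\phi$ and $\eta$ are signed, then $\phi\eta$ and $\phi\nabla\eta$ extend smoothly to $M$. Hence, if one of the two belongs to $\cC$, we may integrate by parts with no interface terms:
\[
Q(\phi,\eta):=\int_M\big(\nabla\phi\cdot\nabla\eta-\fL\phi\eta\big)=\int_M\phi\,L\eta=\int_M\eta\,L\phi .
\]
We write $Q(\phi):=Q(\phi,\phi)$. By \eqref{e:glue}, $u:=\sum_iu_i$ is a signed function with $Lu=0$.

\begin{proposition}[Index bound]\label{p:index}
Every subspace of $\cC$ on which $Q$ is negative definite has dimension at most $k-1$.
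\end{proposition}

\begin{proof}
\textbf{Step 1.} Define a linear map $\ell\colon\cC\to\R^k$ by $\ell_i(\eta):=\int_{\omega_i}u\,L\eta$. We claim that its range is the hyperplane $\{\sum_it_i=0\}$. Indeed, $\sum_i\ell_i(\eta)=\int_M\eta\,Lu=0$. On the other hand, let $\eta$ be supported near a point of $\Sigma_{ij}$. By Green's formula,
\[
\ell_i(\eta)=-\ell_j(\eta)=-\int_{\Sigma_{ij}}\eta\,|\nabla u|,
\]
where the trace of $\eta$ is taken from $\omega_i$. The other components vanish. So the range contains $e_i-e_j$ whenever $\Sigma_{ij}\neq\emptyset$, and the claim follows from the connectedness of the graph.

Thus $\ker\ell$ has codimension $k-1$, and it suffices to show that $Q\ge0$ on $\ker\ell$.

\medskip
\textbf{Step 2.} Suppose that $\phi\in\cC$ satisfies $\ell(\phi)=0$ and $Q(\phi)<0$. By Step 1 there is $\eta\in\cC$ with
\begin{equation}\label{e:eta}
\ell_i(\eta)+\int_{\omega_i}\phi\,L\phi=\frac{Q(\phi)}k\qquad\text{for every }i.
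\end{equation}
We build a competitor from the signed function $v:=u+\eps\phi+\eps^2\eta$. Let $K\subset M$ be a compact set containing the supports of $\phi$ and $\eta$. Choose pairwise disjoint open sets $O_{ij}$, $i<j$, with
\[
\Sigma_{ij}\cap K\subset O_{ij}\subset\omega_i\cup\Sigma_{ij}\cup\omega_j .
\]
On $O_{ij}$ let $\tilde v$ be the smooth function equal to $v$ on $\omega_i$ and to $-v$ on $\omega_j$. There we set $v_i:=\tilde v^+$, $v_j:=\tilde v^-$, and $v_l:=0$ for $l\ne i,j$. Outside $\bigcup O_{ij}$ we set $v_l:=v\mathbf 1_{\omega_l}$ for all $l$.

For small $\eps$, $v$ is positive at all points of $\bigcup_l\omega_l$ outside a fixed compact subset of $\bigcup O_{ij}$. So the two definitions agree near each $\partial O_{ij}$. The functions $v_i$ are therefore Lipschitz, nonnegative and nonzero, with disjoint positivity sets. Moreover
\begin{equation}\label{e:first-order}
|v_i-u_i|\le C\eps,\qquad \frac{v_i-u_i}\eps\to\phi\mathbf 1_{\omega_i}\quad\text{a.e. as }\eps\downarrow0 .
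\end{equation}

\textbf{Step 3.} On the open set $\{v_i>0\}$ the function $v_i$ is smooth, and
\[
Lv_i=\sigma_i\,(\eps L\phi+\eps^2L\eta),
\]
where $\sigma_i=1$ on $\omega_i$ and $\sigma_i=-1$ elsewhere. Test this equation with $(v_i-\delta)^+$ and let $\delta\downarrow0$. Using \eqref{e:first-order} and then \eqref{e:eta}, we obtain
\begin{align*}
\int_S\big(|\nabla v_i|^2-\fL v_i^2\big)&=\int_S\sigma_iv_i\,(\eps L\phi+\eps^2L\eta)\\
&=\eps\,\ell_i(\phi)+\eps^2\Big(\ell_i(\eta)+\int_{\omega_i}\phi\,L\phi\Big)+o(\eps^2)=\eps^2\,\frac{Q(\phi)}k+o(\eps^2).
\end{align*}
For small $\eps$ this is negative for every $i$. The sets $\{v_i>0\}$ then form a partition of energy less than $\fL$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:sphere}}\label{s:proof-sphere}

For $e\in\R^N$ let $\phi_e$ be the restriction of $\partial_eU$ to $\bigcup_i\omega_i$. By \eqref{e:glue} it is a signed function. Since $\partial_eU$ is harmonic in $\{U>0\}$ and homogeneous of degree $\alpha-1$,
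\begin{equation}\label{e:lower}
-\Delta\phi_e=(\alpha-1)(\alpha+N-3)\,\phi_e=(\fL-g)\,\phi_e,\qquad g:=2\alpha+N-3>0 .
\end{equation}

\subsection{Removal of the singular set}

\begin{lemma}\label{l:removal}
Each $\phi_e$ is bounded and has gradient in $L^2(M)$. There are $\phi_{e,\delta}\in\cC$, depending linearly on $e$, such that $\phi_{e,\delta}\to\phi_e$ and $\nabla\phi_{e,\delta}\to\nabla\phi_e$ in $L^2(M)$ as $\delta\downarrow0$. Moreover $Q(\phi_e)=-g\|\phi_e\|^2$.
\end{lemma}

\begin{proof}
Let $\Phi:=(\phi_{e_1},\dots,\phi_{e_N})$. The function $|\Phi|=|\nabla U|$ is continuous on $M$, and it tends to zero at $Z\cap S$ by Theorem \ref{t:regularity}(c). Fix a smooth nondecreasing function $\chi$ which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Put $\chi_\delta:=\chi(|\Phi|/\delta)$. This is a smooth function with compact support in $M$, so $\phi_{e,\delta}:=\chi_\delta\phi_e$ belongs to $\cC$.

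Test \eqref{e:lower} with $\phi_{e,\delta}$ and sum over $e=e_1,\dots,e_N$:
\[
\int_M\Big(\chi_\delta|\nabla\Phi|^2+\frac{|\Phi|}\delta\,\chi'\Big(\frac{|\Phi|}\delta\Big)\big|\nabla|\Phi|\big|^2\Big)=(\fL-g)\int_M\chi_\delta|\Phi|^2 .
\]
The right-hand side is bounded as $\delta\downarrow0$, and $\nabla\Phi=0$ a.e. on $\{\Phi=0\}$. Hence $\nabla\Phi\in L^2(M)$. Next,
\[
|\phi_{e,\delta}-\phi_e|\le2\delta|e|,\qquad |\nabla\phi_{e,\delta}-\nabla\phi_e|\le C|e|\,|\nabla\Phi|\,\mathbf 1_{\{|\Phi|\le2\delta\}},
\]
which gives the convergence. Finally, by \eqref{e:lower},
\[
Q(\phi_e)=\lim_{\delta\downarrow0}Q(\phi_e,\phi_{e,\delta})=\lim_{\delta\downarrow0}\int_M\phi_{e,\delta}\,L\phi_e=-g\|\phi_e\|^2.\qedhere
\]
\end{proof}

\subsection{Proof of (ii)}
Let $E:=\{e\in\R^N:\phi_e=0\}$. By Lemma \ref{l:removal}, the quadratic form $e\mapsto Q(\phi_e)$ is negative definite on $E^\perp$. So is $e\mapsto Q(\phi_{e,\delta})$, for small $\delta$. Proposition \ref{p:index} gives $\dim E^\perp\le k-1$. If $e\in E$, then $\partial_eU_i=0$ a.e. for every $i$. Since $U_i$ is locally Lipschitz, it is invariant under translations along $E$. \qed

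\subsection{Proof of (iii)}
Let $(r,\theta)\in(0,\pi)\times\Sph^{N-2}$ be polar coordinates on $S$ about the pole $e_N$. For $\beta\ge1$ and $f\in H^1(\Sph^{N-2})$ put $w:=(\sin r)^\beta f(\theta)$. The computation which gave \eqref{e:normal} shows that
\begin{equation}\label{e:suspension}
\int_S\big(|\nabla w|^2-\beta(\beta+N-2)w^2\big)=c\int_{\Sph^{N-2}}\big(|\nabla f|^2-\beta(\beta+N-3)f^2\big),
\end{equation}
where $c=\int_0^\pi(\sin r)^{2\beta+N-4}\,dr$. Take $\beta=\alpha_k(N-1)$, and let $f$ range over the ground states of a minimal partition of $\Sph^{N-2}$. This gives $\alpha_k(N)\le\alpha_k(N-1)$.

Conversely, let $N\ge k$. By (ii), after a rotation the $U_i$ do not depend on $x_N$. This means that $u_i=(\sin r)^\alpha f_i(\theta)$, where the $f_i$ are nonzero Lipschitz functions with disjoint positivity sets. Now \eqref{e:suspension} with $\beta=\alpha$ gives $\cR(f_i)=\alpha(\alpha+N-3)$ for every $i$. Hence $\alpha_k(N-1)\le\alpha_k(N)$. \qed

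\part{Radial theory}

\section{Comparison of profiles and proof of Proposition \ref{p:profile}}\label{s:profile}

We return to the notation of Section \ref{s:synopsis} and set $m:=2\alpha+n-2\ge2$. Primes denote derivatives in $r$, and dots denote derivatives in $s$. As in the comparison of isoperimetric profiles \cite{BP}, we show that $I$ is a strict supersolution of the equation satisfied by $I_0$.

\begin{lemma}\label{l:ode}
On $(0,1)$ we have
\[
I_0\ddot I_0-\frac{\dot I_0^2}m+m=0\qquad\text{and}\qquad D:=I\ddot I-\frac{\dot I^2}m+m<0 .
\]
\end{lemma}

\begin{proof}
Since $ds=(I/a)\,dr$, we have
\[
P:=\dot I=\frac{aI'}I=\frac{2aF'}F+(n-2)a',\qquad I\ddot I=aP' .
\]
For the whole sphere $a=\sin r$ and $P=m\cos r$, which gives the first identity.

For the ball we use \eqref{e:radial} together with the identities $a''=-\kappa a$, $(a')^2=1-\kappa a^2$ and $m^2=4\mu+(n-2)^2$. They give the Riccati equation
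\begin{equation}\label{e:riccati}
aP'=\tfrac12(m^2-P^2)-ba^2,\qquad b:=2\Lambda+\tfrac12n(n-2)\kappa .
\end{equation}
Here $b>0$. This is clear if $\kappa\ge0$. If $\kappa=-1$ it holds because $\Lambda$ is at least $(n-1)^2/4$, the bottom of the spectrum of $\Hyp^n$. Note also that $P\to m$ as $r\downarrow0$, and that $P\to-\infty$ as $r\uparrow\rho$.

We claim that
\begin{equation}\label{e:P}
P<ma'\qquad\text{on }(0,\rho).
\end{equation}
The function $ma'$ solves \eqref{e:riccati} with $b$ replaced by $b_0:=\frac12m(m+2)\kappa$. Subtracting the two equations, we find
\[
\Big((P-ma')\sqrt{Ia^m}\Big)'=-(b-b_0)\,a\sqrt{Ia^m}.
\]
The expression in the large brackets vanishes at $r=0$. So $P-ma'$ has the sign of $b_0-b$ on the whole interval. It is negative near $\rho$, and \eqref{e:P} follows.

By \eqref{e:riccati},
\[
D=\Big(\frac12+\frac1m\Big)(m^2-P^2)-ba^2\qquad\text{and}\qquad \Big(1+\frac2m\Big)aP'=D-\frac{2b}ma^2 .
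\]
Differentiating the first formula and inserting the second, we get
\[
aD'=-\Big(1+\frac2m\Big)P\,aP'-2ba^2a'=-PD+\frac{2b}ma^2(P-ma').
\]
Therefore $(ID)'=\frac{2b}m\,aI\,(P-ma')$, which is negative by \eqref{e:P}. Since $ID\to0$ as $r\downarrow0$, we conclude that $D<0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:profile}]
The function $h:=I_0^{1-1/m}-I^{1-1/m}$ is continuous on $[0,1]$ and vanishes at both endpoints. By Lemma \ref{l:ode},
\[
\ddot h>(m-1)\big(I^{-1-1/m}-I_0^{-1-1/m}\big)\qquad\text{on }(0,1).
\]
If $h\ge0$ somewhere in $(0,1)$, then $h$ attains a nonnegative maximum at an interior point. At that point $I\le I_0$, so $\ddot h>0$. This is impossible.
\end{proof}

\section{Conclusion}\label{s:conclusion}

\subsection{Proof of Proposition \ref{p:transplant}}
Regard the warping functions of $B$ and of $\Sph^n$ as functions of $s$, and call them $a$ and $a_0$. Then
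\[
\int_Bu^2=\iint a^2v^2\,d\theta\,ds,\qquad \int_{\Sph^n}(Tu)^2=\iint a_0^2v^2\,d\theta\,ds .
\]
Near $s=0$, both $a$ and $a_0$ are comparable to $s^{1/m}$. Away from $s=0$, $a$ is bounded below and $a_0\le1$. So $T$ is bounded from $L^2(B)$ to $L^2(\Sph^n)$.

Suppose that $u$ is smooth and compactly supported in the punctured ball. Then $Tu$ is smooth and vanishes near the poles, and \eqref{e:normal} gives $q_0(Tu)+\cD(u)=q(u)$. By Proposition \ref{p:profile}, $\cD(u)\ge0$. Hence $\|Tu\|_{H^1}\le C\|u\|_{H^1}$.

Such functions are dense in $H^1_0(B)$, because a point has zero capacity when $n\ge2$. Thus $T$ is bounded from $H^1_0(B)$ to $H^1(\Sph^n)$. The inequality for general $u$ follows by approximation, using Fatou's lemma for the term $\cD$. \qed

\subsection{Proof of Theorem \ref{t:main}}
Let $f_1,\dots,f_k$ be ground states of a minimal partition of $\Sph^{n-1}$. Then $\cR(f_i)\le\mu$, so $q(Ff_i)\le0$ by \eqref{e:normal}. Hence the cone over any minimal partition of $\Sph^{n-1}$ has energy at most $\Lambda$.

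Conversely, let $(\omega_i)$ be a partition of $B$ with energy at most $\Lambda$. Let $u_i=Fv_i$ be ground states of its cells, so that $q(u_i)\le0$. By Proposition \ref{p:transplant}, $q_0(Tu_i)\le0$. The sets $\{Tu_i>0\}$ therefore form a partition of $\Sph^n$ with energy at most $\Lambda_0$. By \eqref{e:constants} this partition is minimal, and by Theorem \ref{t:sphere}(i) each of its cells has eigenvalue exactly $\Lambda_0$. So $q_0(Tu_i)\ge0$ for every $i$, and
\[
0\le\cD(u_i)\le q_0(Tu_i)+\cD(u_i)\le q(u_i)\le0 .
\]

Thus $q(u_i)=0$, which shows that $\fL_k(B)=\Lambda$ and that the cones above are minimal. Also $\cD(u_i)=0$, so $\partial_sv_i=0$ by Proposition \ref{p:profile}. That is, $u_i=F(r)f_i(\theta)$ for some $f_i\in H^1(\Sph^{n-1})$, and \eqref{e:normal} gives $\cR(f_i)=\mu$. The sets $\{f_i>0\}$ therefore form a minimal partition of $\Sph^{n-1}$, and they cover the sphere up to a null set. Each $\omega_i$ contains the cone over $\{f_i>0\}$, and the $\omega_i$ are disjoint. So $\omega_i$ coincides with that cone. This proves (i).

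Statement (ii) is Theorem \ref{t:sphere}(ii) when $n\ge3$, and it is evident for equal arcs when $n=2$. Statement (iii) is the value of $\Lambda$ recorded after \eqref{e:radial}. \qed

\subsection{Proof of Theorem \ref{t:Y}}
Since $\alpha_3=3/2$, Theorem \ref{t:main}(iii) gives $\fL_3(B_1)=j^2_{(n+1)/2}$. By Theorem \ref{t:main}(i), it remains to show that every minimal $3$-partition of $\Sph^{n-1}$ is a $Y$-partition. This is clear for $n=2$.

Let $n\ge3$. By Theorem \ref{t:sphere}(ii), after a rotation the homogeneous extensions of the ground states are functions on $\R^2$. They are continuous, homogeneous of degree $3/2$, and harmonic where positive. Every component of their positivity sets is therefore a sector of angle $2\pi/3$. The three positivity sets are nonempty and disjoint, so each of them is a single sector. \qed

\begin{remark}[The range of $k$]\label{r:sharp}
Theorem \ref{t:main}(i) fails for $n=2$, $k=4$ and large balls in $\Sph^2$. Four equal lunes have energy $6$ and are not minimal on $\Sph^2$, see \cite{HHT2}, so $\fL_4(\Sph^2)<6$. Since a point has zero capacity, $\fL_4(B)\to\fL_4(\Sph^2)$ as the radius of $B$ tends to $\pi$. On the other hand, the cone over four equal arcs always has energy at least $6$.
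\end{remark}

\begin{remark}[Gaussian space]
Replace $B$ by $\R^n$ with the measure $e^{-|x|^2/2}\,dx$; this is equivalent to partitioning for the harmonic oscillator. Then \eqref{e:normal} holds with $\Lambda=\alpha$, $F=cr^\alpha$, $I=c^2r^me^{-r^2/2}$ and $ds=(I/r)\,dr$. Here $P=m-r^2$ and $D=-r^4/m<0$, and the rest of the proof is unchanged. Hence, for $n\ge2$ and $k\le n+1$, the least energy is $\alpha_k$, and the minimal $k$-partitions are again the cones over those of $\Sph^{n-1}$.
\end{remark}

\end{document}
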